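\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\inprod}[2]{\left\langle #1, #2 \right\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Uniform approximation in weak Hilbert spaces]{Uniform approximation
in weak Hilbert spaces:\\ A tower-type answer to a problem of Johnson and Pisier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The uniformity function $k_X(K,n)$ of a Banach space $X$ is the rank needed
to extend the identity of an arbitrary $n$-dimensional subspace to an
operator on $X$ of norm at most $K$. Johnson and Pisier proved that it is
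$O(n)$ for some $K$ exactly when $X$ is a weak Hilbert space, and asked
whether it is then $O(n)$ for every $K>1$. It is shown here that the answer
is negative, already for spaces isomorphic to $\ell_2$. For spaces
$D$-isomorphic to a Hilbert space, the worst possible growth is a tower of
exponentials of height exactly $\lfloor\frac{D-1}{2(K-1)}\rfloor$, whenever
this ratio is not an integer. For every weak Hilbert space and every $K>1$, a
tower of some finite height is an upper bound.
\end{abstract}

\maketitle

\section{Introduction}

The uniform approximation property was introduced by Pe\l czy\'nski and
Rosenthal \cite{PR}, who verified it for the spaces $L_p$. Given a Banach
space $X$ and $K\ge1$, let $k_X(K,n)$ be the least $r$ such that every
subspace $E\subseteq X$ of dimension at most $n$ admits an operator
$T:X\to X$ with
\[Tx=x\ \text{ for }x\in E,\qquad\|T\|\le K,\qquad\rank T\le r.\]
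The space has the uniform approximation property if, for some $K$, this
{\em uniformity function} is finite for all $n$. Its growth in the classical
spaces was studied by Figiel, Johnson and Schechtman \cite{FJS}, who proved an
exponential lower bound for $L_1$, and by Bourgain \cite{Bou}, who showed that
for $1<p<\infty$, $p\ne2$, it is at most exponential but not polynomial.

The slowest possible growth was characterized by Johnson and Pisier \cite{JP}:
there is a $K$ with $k_X(K,n)=O(n)$ if and only if $X$ is a weak Hilbert space
in the sense of \cite{Pis-wH}. (This means that every finite-dimensional
subspace of $X$ contains a subspace of proportional dimension which is
uniformly Euclidean and uniformly complemented in $X$.) They then posed the
following question \cite[Problem 3.3]{JP}.
\begin{quote}
{\em If $X$ is a weak Hilbert space, then is $k_X(K,n)$ proportional to $n$
for all $K>1$?}
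\end{quote}
There is a good reason to expect the size of $K$ to be unimportant. By a
theorem of Grothendieck \cite{Gro}, a reflexive space with the approximation
property has the metric approximation property. Lindenstrauss and Tzafriri
\cite{LT} proved the uniform counterpart: in a superreflexive space with the
uniform approximation property, $k_X(K,n)$ is finite for every $K>1$. As is
pointed out in \cite{JP}, this applies to weak Hilbert spaces, which are
superreflexive, but the argument does not turn a good bound for large $K$ into
a good bound for $K$ near $1$.

The results below show that no such transfer is possible, and identify what
takes its place. The question already has a negative answer for equivalent
norms on $\ell_2$. As $K$ decreases to $1$, the worst-case uniformity function
of such a norm passes through an explicit sequence of thresholds, and gains
one exponential at each of them.

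This behavior may be compared with that of Szemer\'edi's regularity lemma
\cite{Sze}. There a partition is refined until a bounded energy stops
increasing, each refinement costs an exponential, and Gowers \cite{Gow} showed
that a tower cannot be avoided. The upper bounds here use the same energy
increment idea, with partitions obtained by discretizing finite-dimensional
projections of a random vector. In the present setting the energy can be
accounted for without loss, so that the height of the tower is found exactly.

Some notation is needed for the statements. All spaces are real, and $B_X$ is
the closed unit ball of $X$. A space $X$ is {\em $D$-isomorphic to a Hilbert
space} if it carries an inner product whose norm $|\cdot|$ satisfies
\begin{equation}\label{equiv}
D^{-1/2}|x|\le\|x\|\le D^{1/2}|x|\qquad(x\in X).
\end{equation}
In that case $|T|$ denotes the norm of an operator $T$ with respect to
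$|\cdot|$, so that $D^{-1}|T|\le\|T\|\le D|T|$. Towers of exponentials are
written
\[\exp_0(s):=s,\qquad\exp_{h+1}(s):=e^{\exp_h(s)}.\]

\begin{thm}\label{upper}
Let $X$ be $D$-isomorphic to a Hilbert space, let $h\ge0$ be an integer, and
suppose that $K>1+\frac{D-1}{2h+2}$. There is a $C$ depending only on $D$, $K$
and $h$ such that
\[k_X(K,n)\le\exp_h(Cn)\qquad\text{for all }n\ge1.\]
\end{thm}

\begin{thm}\label{lower}
For every $D>1$ there is a space $X_D$, $D$-isomorphic to $\ell_2$, with the
following property. If $h\ge1$ is an integer and $1\le K<1+\frac{D-1}{2h}$,
then there is a $c>0$ such that
\[k_{X_D}(K,n)\ge\exp_h(cn)\qquad\text{for all sufficiently large }n.\]
\end{thm}

The method behind Theorem \ref{upper} also gives a quantitative form of the
theorem of Lindenstrauss and Tzafriri.

\begin{thm}\label{general}
Let $X$ be an infinite-dimensional superreflexive space, and suppose that
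$k_X(\lambda,n)<\infty$ for some $\lambda\ge1$ and all $n$. Let
$F(n):=2^{k_X(\lambda,n)}$, and write $F^{\circ\ell}$ for the $\ell$-fold
iterate of $F$. There are $C$ and $q$, depending only on $X$ and $\lambda$,
such that for $0<\epsilon<1$ and $n\ge1$,
\[k_X(1+\epsilon,n)\le F^{\circ\ell}(n),\qquad
\ell=\lceil C\epsilon^{-q}\rceil.\]
\end{thm}

\noindent{\bf Remark:} If \eqref{equiv} holds and $P$ is an orthogonal
projection, then $|2P-I|=1$, and hence $\|P\|\le\frac{D+1}{2}$. Thus
$k_{X_D}(K,n)=n$ for $K\ge\frac{D+1}{2}$, while by Theorem \ref{lower} the
growth is at least exponential for every smaller $K$.

\medskip

The thresholds in Theorems \ref{upper} and \ref{lower} are the same, which
yields the following.

\begin{cor}\label{staircase}
Let $D,K>1$, suppose that $\frac{D-1}{2(K-1)}$ is not an integer, and let $h$
be its integer part. There are $c,C>0$ such that for all sufficiently large
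$n$,
\[\exp_h(cn)\le k_{X_D}(K,n)\le\sup_Xk_X(K,n)\le\exp_h(Cn),\]
where the supremum is over all spaces $D$-isomorphic to a Hilbert space.
\end{cor}

For an arbitrary weak Hilbert space, the answer to the question of Johnson and
Pisier takes the following form.

\begin{cor}\label{weak}
Let $X$ be an infinite-dimensional weak Hilbert space and let $K>1$.
\begin{enumerate}
\item There is an $h$ such that $k_X(K,n)\le\exp_h(n)$ for all $n$.
\item For every $h$ there is a renorming $Y$ of $X$ such that
$k_Y(K,n)\ge\exp_h(n)$ for all sufficiently large $n$.
\end{enumerate}
\end{cor}

\noindent{\bf Remark:} Taking $D$ close to $1$ in Theorem \ref{lower} gives
counterexamples arbitrarily close to $\ell_2$. Taking $D$ large shows that no
single value of $K$ gives proportional growth in all weak Hilbert spaces. At
the critical values $K=1+\frac{D-1}{2h}$ with $h\ge2$, the theorems place the
worst-case growth between towers of heights $h-1$ and $h$; the precise
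behavior at these values is not determined here.

\subsection{Sharpness}\label{sharp}

This subsection contains the example which proves Theorem \ref{lower}. It uses
a device going back to Enflo \cite{Enf}: the normalized traces of an operator
on a sequence of growing blocks are compared through a telescoping sum. Here
each block has a basis indexed by an almost orthogonal family in the preceding
block, so the dimensions grow exponentially at every step.

Fix $D>1$, an integer $h\ge1$ and $\eta\in(0,1)$, and put
$t:=\frac{D-1}{2h}$. Let $n$ be so large that every integer $m\ge n$ satisfies
\[m\ge\eta^{-2},\qquad\lfloor e^{\eta^2m/8}\rfloor\ge\eta^{-2}m,\qquad
e^{-\eta^2m/4}<\tfrac12.\]
Define $n_0:=n$ and $n_{j+1}:=\lfloor e^{\eta^2n_j/8}\rfloor$. Let
$H_j=\R^{n_j}$, with orthonormal basis $(e_{j,a})_{a\le n_j}$, and form the
orthogonal sum
\[H:=\R u\oplus H_0\oplus\cdots\oplus H_h,\]
where $u$ is a unit vector. Write $P_j$ for the orthogonal projection onto
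$H_j$. The subspace which will be hard to approximate is $E:=\R u\oplus H_0$,
of dimension $n+1$.

For each $0\le j<h$ there are vectors $v_{j,a}\in H_j$, $1\le a\le n_{j+1}$,
with all coordinates equal to $\pm n_j^{-1/2}$, such that
\begin{equation}\label{almost-orth}
\big|\inprod{v_{j,a}}{v_{j,b}}-\delta_{ab}\big|\le\eta\quad\text{for all }a,b,
\end{equation}
and such that, in the Hilbert--Schmidt norm,
\begin{equation}\label{isotropic}
\bigg\|\frac1{n_{j+1}}\sum_av_{j,a}\otimes v_{j,a}-\frac1{n_j}P_j\bigg\|_{HS}
\le\frac2{\sqrt{n_{j+1}}}.
\end{equation}
Indeed, choose the signs independently and uniformly. By Hoeffding's
inequality, \eqref{almost-orth} fails with probability at most
$n_{j+1}^2e^{-\eta^2n_j/2}\le e^{-\eta^2n_j/4}<\frac12$. The square of the left
side of \eqref{isotropic} has mean at most $1/n_{j+1}$, so \eqref{isotropic}
fails with probability at most $\frac14$.

Now let $\omega=(s_j,a_j)_{0\le j<h}$ have independent entries, with $s_j$
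uniform in $\{-1,1\}$ and $a_j$ uniform in $\{1,\ldots,n_{j+1}\}$. Define two
random vectors in $H$ by
\begin{align*}
\xi(\omega)&:=u+\sqrt t\sum_{j=0}^{h-1}s_j\big(v_{j,a_j}+e_{j+1,a_j}\big),\\
\zeta(\omega)&:=u+\sqrt t\sum_{j=0}^{h-1}s_j\big(v_{j,a_j}-e_{j+1,a_j}\big).
\end{align*}
For any two outcomes $\omega$ and $\omega'$,
\begin{align*}
\inprod{\xi(\omega)}{\zeta(\omega')}=1
&+t\sum_{j=0}^{h-1}s_js_j'\Big(\langle v_{j,a_j},v_{j,a_j'}\rangle
-\delta_{a_ja_j'}\Big)\\
&+t\sum_{j=1}^{h-1}\Big(s_{j-1}s_j'\langle e_{j,a_{j-1}},v_{j,a_j'}\rangle
-s_js_{j-1}'\langle v_{j,a_j},e_{j,a_{j-1}'}\rangle\Big).
\end{align*}
Each inner product in the last line has modulus $n_j^{-1/2}\le\eta$, so by
\eqref{almost-orth} the whole expression is within $3ht\eta$ of $1$. In the
same way, $|\xi|^2$ and $|\zeta|^2$ are at most $1+2ht+2ht\eta$. Since
$2ht=D-1$, setting $\beta:=1+2D\eta$ gives
\begin{equation}\label{pairings}
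|\xi(\omega)|^2\le\beta D,\qquad|\zeta(\omega')|^2\le\beta D,\qquad
|\inprod{\xi(\omega)}{\zeta(\omega')}|\le\beta.
\end{equation}

Next let $S$ be any operator on $H$ which is the identity on $E$, and put
$\tau_j:=\tr(P_jSP_j)/n_j$. Then
\[\tau_0=1,\qquad|\tau_h|\le|S|\,\frac{\rank S}{n_h}.\]
Averaging over the signs gives
\[\E\inprod{S\xi}{\zeta}=1+t\sum_{j=0}^{h-1}
\E\inprod{S(v_{j,a_j}+e_{j+1,a_j})}{v_{j,a_j}-e_{j+1,a_j}}.\]
The $j$th summand expands into four terms. First,
$\E\inprod{Se_{j+1,a_j}}{e_{j+1,a_j}}=\tau_{j+1}$. Second, since
$\|P_jSP_j\|_{HS}\le\sqrt{n_j}\,|S|$ and $n_j/n_{j+1}\le\eta^2$, it follows from
\eqref{isotropic} that
\[\big|\E\inprod{Sv_{j,a_j}}{v_{j,a_j}}-\tau_j\big|\le2\eta|S|.\]
Third,
\[\big|\E\inprod{Se_{j+1,a_j}}{v_{j,a_j}}\big|
\le\big(\E|P_jSe_{j+1,a_j}|^2\big)^{1/2}
\le\frac{\|P_jS\|_{HS}}{\sqrt{n_{j+1}}}\le\eta|S|,\]
and the same estimate with $S^*$ in place of $S$ bounds the fourth term. The
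$j$th summand is therefore at least $\tau_j-\tau_{j+1}-4\eta|S|$. Summing over
$j$, and using $t\le D$ and $4ht\le2D$,
\begin{equation}\label{trace}
\E\inprod{S\xi}{\zeta}\ge1+t-D|S|\left(2\eta+\frac{\rank S}{n_h}\right).
\end{equation}

It remains to define the norm. Carry out the construction for every $h\ge1$,
every $\eta\in\{\frac12,\frac13,\ldots\}$ and every admissible $n$. Enumerate
the resulting objects as $H^{(i)},E^{(i)},\xi^{(i)},\zeta^{(i)},\beta_i$, and
identify $\ell_2$ with the orthogonal sum of the $H^{(i)}$. Let $X_D$ be this
space with the norm
\[\|x\|:=\max\Big\{D^{-1/2}|x|,\
\sup_{i,\omega}\beta_i^{-1/2}\big|\langle x,\zeta^{(i)}(\omega)\rangle\big|
\Big\}.\]
By \eqref{pairings}, this norm satisfies \eqref{equiv}, and all the vectors
$\beta_i^{-1/2}\xi^{(i)}(\omega)$ lie in its unit ball.

Suppose now that $h\ge1$ and $\gamma:=1+\frac{D-1}{2h}-K>0$. Fix one of the
above values of $\eta$ with $\eta\le\gamma/(8D^2K)$, and for large $n$ consider
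the block $H$ with parameters $(h,\eta,n)$. Let $T$ be an operator on $X_D$
which is the identity on $E$ and has $\|T\|\le K$. Its compression $S$ to $H$
is the identity on $E$, with $|S|\le DK$ and $\rank S\le\rank T$. By the
definition of the norm, $\inprod{S\xi}{\zeta}=\inprod{T\xi}{\zeta}\le\beta K$.
Comparing this with \eqref{trace} gives
\[D^2K\,\frac{\rank T}{n_h}\ge\gamma-2DK\eta-2D^2K\eta\ge\frac\gamma2,\]
and so
\[k_{X_D}(K,n+1)\ge\frac{\gamma}{2D^2K}\,n_h.\]
If $0<c<\eta^2/8$, induction on $j\ge1$ shows that $n_j/\exp_j(cn)\to\infty$ as
$n\to\infty$. Theorem \ref{lower} follows, after decreasing $c$ to pass from
$n$ to $n+1$.

\section{Proofs}

Corollary \ref{staircase} is a combination of Theorems \ref{upper} and
\ref{lower}, together with the trivial bound $k_{X_D}(K,n)\ge n$ when $h=0$.
What is left is to prove Theorems \ref{upper} and \ref{general} and Corollary
\ref{weak}.

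All probability spaces in this section are finite. Two standard facts are used
repeatedly. By comparison of volumes, a ball of radius $\rho$ in an
$m$-dimensional normed space can be partitioned into at most $(1+4\rho/\eta)^m$
sets of diameter at most $\eta$. Also, when $X$ is reflexive, closed balls in
the space of operators on $X$ are compact in the weak operator topology.

The following form of the minimax theorem allows the approximating operator to
be chosen after a random test vector has been given.

\begin{lemma}\label{minimax}
Let $\cT$ be a convex set of operators on $X$ which is compact in the weak
operator topology. Suppose that for every random pair $(\xi,\xi^*)$ in
$B_X\times B_{X^*}$ there is a $T\in\cT$ with $\E\,\xi^*(T\xi)\le\kappa$. Then
some $T\in\cT$ has $\|T\|\le\kappa$.
\end{lemma}

\begin{proof}
Let $\Phi\subseteq B_X\times B_{X^*}$ be finite. The image of $\cT$ under
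$T\mapsto(x^*(Tx))_{(x,x^*)\in\Phi}$ is a compact convex subset of $\R^\Phi$.
If it were disjoint from $(-\infty,\kappa]^\Phi$, strict separation would give
a probability measure on $\Phi$ contradicting the hypothesis. The closed sets
$\{T\in\cT:x^*(Tx)\le\kappa\}$, for $(x,x^*)\in B_X\times B_{X^*}$, thus have
the finite intersection property, and so they have a common point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Identify $X^*$ with $X$ through the inner product. By \eqref{equiv}, both $B_X$
and $B_{X^*}$ lie in the Euclidean ball of radius $\sqrt D$. Choose
$\eta\in(0,1)$ with
\[1+\frac{D-1}{2h+2}+2D\eta\le K,\]
and let $E$ be a subspace of dimension at most $n$. Put
\[L:=1+\frac{4\sqrt D}{\eta},\qquad M_0:=n+2,\qquad M_{j+1}:=(2L)^{M_j}.\]
Let $\cT$ be the set of self-adjoint operators $T$ which are the identity on
$E$ and satisfy $0\le T\le I$ and $\tr T\le M_h$. This set is convex. It is
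compact in the weak operator topology, because the trace is lower
semicontinuous on positive operators.

Let $(\xi,\xi^*)$ be a random pair in $B_X\times B_{X^*}$. The first step is to
construct a filtration $\cF_0\subseteq\cdots\subseteq\cF_{h+1}$, starting from
the trivial algebra $\cF_0$. Write
\[x_j:=\E[\xi\,|\,\cF_j],\qquad y_j:=\E[\xi^*\,|\,\cF_j].\]
Suppose that $\cF_j$ has been defined and has $N_j$ atoms, with
$n+2N_j\le M_j$. Let $Q_j$ be the orthogonal projection onto the span of $E$
and all the values of $x_j$ and $y_j$. Its rank is at most $M_j$, so
$Q_j\in\cT$ for $j\le h$. Obtain $\cF_{j+1}$ by splitting each atom of $\cF_j$
into at most $L^{M_j}$ pieces, on each of which the values of $Q_j\xi$ form a
set of Euclidean diameter at most $\eta$. Then
$n+2N_{j+1}\le M_jL^{M_j}\le M_{j+1}$, and the construction can continue.

The choice of $\cF_{j+1}$ ensures that $|Q_j\xi-Q_jx_{j+1}|\le\eta$. Since
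$Q_jx_{j+1}$ is $\cF_{j+1}$-measurable,
\begin{equation}\label{discretize}
\E\inprod{Q_j\xi}{\xi^*}\le w_j+\eta\sqrt D,\qquad
w_j:=\E\inprod{Q_jx_{j+1}}{y_{j+1}}.
\end{equation}

The second step is to show that one of $w_0,\ldots,w_h$ is small. Let
$g_j:=\E\inprod{x_j}{y_j}$. By convexity $x_j\in B_X$ and $y_j\in B_{X^*}$, so
$g_j\le1$. Let $d_j:=x_{j+1}-x_j$ and $d_j^*:=y_{j+1}-y_j$. The projection
$Q_j$ is self-adjoint and fixes $x_j$ and $y_j$, and martingale differences are
orthogonal to the past. Hence
\[w_j=g_j+\E\inprod{Q_jd_j}{d_j^*},\qquad g_{j+1}=g_j+\E\inprod{d_j}{d_j^*}.\]
Since $2Q_j-I$ is a Euclidean isometry, it follows that
\[2w_j-g_j-g_{j+1}=\E\inprod{(2Q_j-I)d_j}{d_j^*}
\le\tfrac12\big(\E|d_j|^2+\E|d_j^*|^2\big).\]
By orthogonality, the sum of the right sides over $0\le j\le h$ is
\[\tfrac12\big(\E|x_{h+1}|^2+\E|y_{h+1}|^2\big)
-\tfrac12\big(|x_0|^2+|y_0|^2\big)\le D-g_0.\]
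Therefore
\[2\sum_{j=0}^hw_j\le D+2(g_1+\cdots+g_h)+g_{h+1}\le D+2h+1,\]
and some $j\le h$ has $w_j\le1+\frac{D-1}{2h+2}$. By \eqref{discretize} and
Lemma \ref{minimax}, there is a $T\in\cT$ with
\[\|T\|\le1+\frac{D-1}{2h+2}+\eta\sqrt D.\]

Finally, let $T'$ be obtained from the positive trace class operator $T$ by
replacing all eigenvalues smaller than $\eta$ with $0$. The subspace $E$ lies
in the eigenspace of the eigenvalue $1$, so $T'$ is still the identity on $E$.
Moreover $\|T'\|\le\|T\|+D\eta\le K$ and $\rank T'\le M_h/\eta$. Repeated use
of the inequality $A\exp_j(s)\le\exp_j(As)$, valid for $A,s\ge1$, shows that
$M_h/\eta\le\exp_h(Cn)$ with $C=3\eta^{-1}(\log 2L)^h$.
\end{proof}

Outside Hilbert space, two ingredients of this proof have to be replaced: the
orthogonality of martingale differences, and the spectral truncation. Both
replacements rest on the following consequence of Pisier's renorming theorem
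\cite{Pis-mart}.

\begin{thm}[Pisier]\label{pisier}
If $X$ is superreflexive, there are $1<p\le2\le q<\infty$ and $A\ge1$ with the
following properties. Every martingale $(x_j)$ with values in $B_X$ satisfies
\[\sum_j\E\|x_{j+1}-x_j\|^q\le A^q.\]
If $z_1,\ldots,z_m$ all lie in $B_X$, or all lie in $B_{X^*}$, and
$\sigma_1,\ldots,\sigma_m$ are independent random signs, then
$\E\|\sum_i\sigma_iz_i\|\le Am^{1/p}$.
\end{thm}

The next lemma is an application of Maurey's empirical method (see
\cite{Pis-Mau}), in which the operator norm is treated as the supremum of a
stochastic process.

\begin{lemma}\label{sampling}
Let $X$, $p$ and $A$ be as in Theorem \ref{pisier}, and let $R,m\ge1$ be
integers. Suppose that $T$ lies in the weak operator closure of the convex hull
of the operators of norm at most $\lambda$ and rank at most $R$. Then there is
an operator $U$ of rank at most $m$ with
\[\|T-U\|\le16A\lambda R\,m^{\frac1p-1}.\]
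\end{lemma}

\begin{proof}
Suppose first that $T$ lies in the convex hull itself. Using an Auerbach basis
of its range, an operator of norm at most $\lambda$ and rank at most $R$ can be
written as $\lambda\sum_{i=1}^Rz_i^*\otimes z_i$ with $z_i\in B_X$ and
$z_i^*\in B_{X^*}$. Hence $T=\lambda R\,\E[z^*\otimes z]$ for some random pair
$(z,z^*)$ in $B_X\times B_{X^*}$. Take $m$ independent copies $(z_i,z_i^*)$ of
this pair, and let
\[U:=\frac{\lambda R}m\sum_{i=1}^mz_i^*\otimes z_i.\]
By symmetrization,
\[\E\|T-U\|\le\frac{2\lambda R}m\,\E\sup_{x\in B_X,\,x^*\in B_{X^*}}
\bigg|\sum_{i=1}^m\sigma_i\,z_i^*(x)\,x^*(z_i)\bigg|.\]
Write $ab=\varphi(a+b)-\varphi(a-b)$ with $\varphi(s)=s^2/4$. This function is
$1$-Lipschitz on $[-2,2]$ and vanishes at $0$, so the contraction principle
\cite[Theorem 4.12]{LeT} gives
\[\E\sup_{s\in V}\Big|\sum_i\sigma_i\varphi(s_i)\Big|
\le2\,\E\sup_{s\in V}\Big|\sum_i\sigma_is_i\Big|\]
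for every $V\subseteq[-2,2]^m$. Applying it to both terms, conditionally on the
sample, yields
\[\E\|T-U\|\le\frac{8\lambda R}m\bigg(\E\Big\|\sum_i\sigma_iz_i^*\Big\|
+\E\Big\|\sum_i\sigma_iz_i\Big\|\bigg)\le16A\lambda R\,m^{\frac1p-1}=:\delta.\]

Thus the convex hull is contained in the sum of the ball of radius $\delta$ and
the set $\{U:\|U\|\le\lambda R,\ \rank U\le m\}$. Both sets are compact in the
weak operator topology, since the rank condition amounts to the vanishing of
all determinants $\det(x_i^*(Ux_l))_{i,l\le m+1}$. Their sum is therefore
closed, and contains the closure of the convex hull.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $p,q,A$ be as in Theorem \ref{pisier}, and write $f(m):=k_X(\lambda,m)$.
This function is nondecreasing, and $f(m)\ge m$. In particular $F(m)\ge m+1$.
At the cost of $\lceil C_0/\epsilon\rceil$ additional iterations of $F$, it may
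therefore be assumed that $n\ge C_0/\epsilon$, where $C_0$ is a large constant
depending on $p$, $A$ and $\lambda$. Put
\[\eta:=\frac\epsilon3,\qquad
h:=\bigg\lceil\Big(\frac{A\lambda}\eta\Big)^q\bigg\rceil,\qquad
L:=\bigg\lceil1+\frac{4\lambda}\eta\bigg\rceil,\]
and
\[M_0:=n+1,\qquad M_{j+1}:=M_jL^{f(M_j)},\qquad R:=f(M_{h-1}).\]
Let $E$ have dimension at most $n$. Let $\cS$ be the set of operators of norm
at most $\lambda$ and rank at most $R$ which are the identity on $E$, and let
$\cT$ be the weak operator closure of its convex hull.

Given a random pair $(\xi,\xi^*)$ in $B_X\times B_{X^*}$, build a filtration as
follows, with $\cF_0$ trivial and $x_j:=\E[\xi\,|\,\cF_j]$. Suppose that $j<h$
and that $\cF_j$ has $N_j$ atoms, with $n+N_j\le M_j$. Choose $T_j$, of norm at
most $\lambda$ and rank at most $f(M_j)$, which fixes every point of $E$ and
every value of $x_j$. Then $T_j\in\cS$. Obtain $\cF_{j+1}$ by splitting each
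atom into at most $L^{f(M_j)}$ pieces, on each of which the values of $T_j\xi$
form a set of diameter at most $\eta$. Then $n+N_{j+1}\le M_{j+1}$, and
\[\|T_j\xi\|\le\|T_jx_{j+1}\|+\eta\le1+\lambda\|x_{j+1}-x_j\|+\eta.\]
By Theorem \ref{pisier}, some $j<h$ has
$\E\|x_{j+1}-x_j\|\le Ah^{-1/q}\le\eta/\lambda$. For this $j$,
$\E\,\xi^*(T_j\xi)\le1+2\eta$. Lemma \ref{minimax} now provides $T\in\cT$ with
$\|T\|\le1+2\eta$, and this $T$ is the identity on $E$.

By Lemma \ref{sampling}, there is a $U$ with $\|T-U\|\le\frac\eta{n+1}$ and
rank at most
\[m:=\bigg\lceil\Big(\frac{16A\lambda R(n+1)}\eta\Big)^{\frac p{p-1}}
\bigg\rceil.\]
Let $P$ be a projection onto $E$ with $\|P\|\le n$, and put $T':=U+(T-U)P$.
Then $T'$ is the identity on $E$ and $\rank T'\le m+n$. Since
$T-T'=(T-U)(I-P)$, also $\|T'\|\le1+3\eta=1+\epsilon$.

It remains to estimate $m+n$. If $C_0$ is large enough, then $L\le n$. Writing
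$r=f(M_j)\ge M_j>n$,
\[M_{j+1}\le r^{r+1}\le2^{2^r}\le F(F(M_j)).\]
Since $M_0\le F(n)$, this gives $M_{h-1}\le F^{\circ(2h-1)}(n)$. Moreover
$R\ge n+1>C_0/\epsilon$, so for $C_0$ large enough,
\[m+n\le R^{\frac{3p}{p-1}}+R\le2^R=F(M_{h-1})\le F^{\circ2h}(n).\]
The total number of iterations is at most $2h+\lceil C_0/\epsilon\rceil$, which
is bounded by $C\epsilon^{-q}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weak}]
A weak Hilbert space is superreflexive, and $k_X(\lambda,n)=O(n)$ for some
$\lambda$; see \cite{JP}. The function $F$ of Theorem \ref{general} is then
bounded by a tower of fixed height, and the first assertion follows.

For the second, note that $X$ has nontrivial type. By the theorems of Figiel
and Tomczak-Jaegermann \cite{FT} and Pisier \cite{Pis-K}, there is then a
$B\ge1$ such that for every $m$ there are operators $J:\ell_2^m\to X$ and
$Q:X\to\ell_2^m$ with $QJ=I$, $\|J\|\le1$ and $\|Q\|\le B$.

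Choose $D$ with $K<1+\frac{D-1}{2(h+1)}$, and let $H^{(i)}$ be the blocks
constructed for this $D$ in Section \ref{sharp}. There are operators
$J_i:H^{(i)}\to X$ and $Q_i:X\to H^{(i)}$ with
\[\|J_i\|\le1,\qquad\|Q_i\|\le B,\qquad Q_iJ_i=I,\qquad
Q_iJ_l=0\ \text{ for }i\ne l.\]
To see this, suppose that they have been found for all $l<i$, and take $J,Q$ as
above with $m=\dim H^{(i)}+2\sum_{l<i}\dim H^{(l)}$. Identify $H^{(i)}$ with a
subspace of $\ell_2^m$ which, for each $l<i$, lies in the kernel of $Q_lJ$ and
is orthogonal to the range of $QJ_l$. Let $J_i$ be the restriction of $J$ to
this subspace, and let $Q_i$ be $Q$ followed by the orthogonal projection onto
it.

Let $Y$ be $X$ with the norm
\[\|x\|_Y:=\max\Big\{D^{-1/2}\|x\|,\
\sup_{i,\omega}\beta_i^{-1/2}\big|\langle Q_ix,\zeta^{(i)}(\omega)\rangle\big|
\Big\}.\]
By \eqref{pairings}, $D^{-1/2}\|x\|\le\|x\|_Y\le BD^{1/2}\|x\|$, and the vectors
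$\beta_i^{-1/2}J_i\xi^{(i)}(\omega)$ lie in $B_Y$. Suppose that $T$ has norm at
most $K$ on $Y$ and is the identity on $J_iE^{(i)}$. Then $S:=Q_iTJ_i$ is the
identity on $E^{(i)}$, and
\[|S|\le B^2DK,\qquad\langle S\xi^{(i)},\zeta^{(i)}\rangle\le\beta_iK.\]
Apply \eqref{trace} to the blocks with parameters $(h+1,\eta,n)$, where $\eta$
is small in terms of $B,D,K,h$. As at the end of Section \ref{sharp}, this
gives $k_Y(K,n)\ge\exp_{h+1}(cn)$ for some $c>0$ and all large $n$, and the
right side eventually exceeds $\exp_h(n)$.
\end{proof}

\end{document}
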